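\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{Johnson--Lindenstrauss Transforms and\\ Optimal Sparse Regression Sketches in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the time needed to apply an oblivious sketch $S\in\R^{m\times n}$ that preserves the Euclidean norm of any fixed vector up to a factor $1\pm\eps$ with probability $1-\delta$. The optimal number of rows is $m=\Theta(\log(1/\delta)/\eps^2)$. Ailon and Liberty reached time $O(n\log m)$ for $m\le n^{1/2-\gamma}$ in 2008, and it has remained open whether time $O(n)$ is possible.

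We show that it is possible for all $m\le n^{1-\gamma}$, where $\gamma>0$ is any constant. More generally, we give a Johnson--Lindenstrauss transform of optimal dimension that can be applied to every vector in time $O_\gamma(n+m^{1+\gamma})$. Apart from a common rescaling of the outputs, it only adds and subtracts.

The main ingredient is a deterministic algorithm that computes any $n^{1-\gamma}$ prescribed coefficients of the length-$n$ Walsh--Hadamard transform exactly in time $O_\gamma(n)$. It rests on a recursion that lets each subproblem discard most of its data and repairs the missing answers with an erasure code.

As a consequence, a sketch for $k$-sparse least squares on an $n\times d$ matrix, with the optimal $m=O(k\log(ed/k)/\eps^2)$ rows, can be computed in time $O(nd)$ whenever $m\le n^{1-\gamma}$. For dense inputs in this range there is thus no trade-off between speed and dimension, which answers the $\ell_2$ case of a question of Mai et al. We also obtain linear time restricted isometries of optimal dimension and linear time sketches for LASSO regression.
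\end{abstract}

\clearpage
\tableofcontents
\clearpage

\section{Introduction}
An oblivious sketch replaces a regression instance $A\in\R^{n\times d}$, $b\in\R^n$ by the smaller instance $SA$, $Sb$, where $S\in\R^{m\times n}$ is drawn without looking at the data. It has two costs: the number $m$ of rows, and the time spent on forming $SA$. In $k$-sparse least squares one minimizes $\norm{Ax-b}_2$ over vectors with at most $k$ non-zero entries. For this problem Mai, Munteanu, Musco, Rao, Schwiegelshohn and Woodruff \cite{MMMRSW23} determined the first cost: a $(1+\eps)$-approximation takes $m=\Theta(k\log(d/k)/\eps^2)$ rows. Their sketch is a dense Gaussian matrix, and they end by asking how much dimension has to be given up in return for speed.

This is an instance of an older problem. The upper bound of \cite{MMMRSW23} uses only the following property of Gaussian matrices \cite{JL84}, with $\log(1/\delta)$ of order $k\log(d/k)$.

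\begin{definition}
A random matrix $S\in\R^{m\times n}$ is an $(\eps,\delta)$-\emph{Johnson--Lindenstrauss (JL) transform} if for every $x\in\R^n$,
\[
\pr\big[(1-\eps)\norm{x}_2\le\norm{Sx}_2\le(1+\eps)\norm{x}_2\big]\ge 1-\delta .
\]
\end{definition}

The optimal dimension of a JL transform is $\Theta(\min\{n,\log(1/\delta)/\eps^2\})$ \cite{JW13,KMN11}. The optimal time has been studied since the work of Ailon and Chazelle \cite{AC09}. Ailon and Liberty \cite{AL09} achieved $O(n\log m)$ for $m\le n^{1/2-\gamma}$. Later constructions allow larger $m$, but keep a logarithmic factor in the time. Fandina, H{\o}gsgaard and Larsen \cite{FHL23} observe that nothing rules out time $O(n)$, and they take first steps towards a lower bound. This leaves the following question.

\begin{center}
\emph{Can a sketch of optimal dimension be applied\\ in time proportional to the length of its input?}
\end{center}

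We prove that it can, for every accuracy and failure probability, provided that the sketch compresses by some fixed power of $n$, i.e., $m\le n^{1-\gamma}$. No assumption is made on the input vector, and the bound holds for one vector at a time.

In the standard constructions the logarithmic factor comes from the Walsh--Hadamard transform, which needs $\Omega(n\log n)$ additions and subtractions \cite{Mor73}. A sketch uses only some of the outputs of this transform. Deleting the unused gates of the butterfly network leaves $O(n\log m)$ operations for $m$ outputs, and when $m$ is a power of $n$ this saves only a constant factor. We show that pruning the network is not the best one can do: any $n^{1-\gamma}$ outputs can be computed with $O_\gamma(n)$ additions and subtractions. In particular, the familiar subsampled randomized Hadamard transform is itself a linear time map in this range.

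\subsection{Related work}
The fast JL transform of \cite{AC09} multiplies by random signs, a Hadamard matrix and a sparse random matrix. Besides \cite{AL09}, constructions of optimal dimension were given by Bamberger and Krahmer \cite{BK21}, Jain, Pillai, Sah, Sawhney and Smith \cite{JPSSS22}, and Chiclana \cite{Chi26}. The last two take time $O(n\log n)$ when $\log(1/\delta)$ is at most about $\eps\sqrt n$. Ailon and Rauhut \cite{AR14} treat the related problem for the restricted isometry property (RIP). If one accepts extra logarithmic factors in the dimension, time $O(n\log n)$ is available for all $m$ \cite{RV08,AL13,KW11}. See \cite{BIK26,SX26} for recent progress on these factors.

Sparse JL matrices can be applied in time $O(n\log(1/\delta)/\eps)$ \cite{KN14}, and their sparsity is nearly optimal \cite{NN13}. Linear time was known in a few special situations. The lean Walsh transform of Liberty, Ailon and Singer \cite{LAS11} achieves it for vectors with small $\norm{x}_\infty/\norm{x}_2$. The mailman algorithm \cite{LZ09} achieves it for $m=O(\log n)$. CountSketch takes linear time, but its dimension $O(1/(\eps^2\delta))$ is useful only for $\delta>1/n$. CountSketch also embeds the entire column space of $A$ when $n$ is larger than about $d^2/\eps^2$; see \cite{CW13,Woo14}. This does not help in the regime $d\ge n$ that motivates sparse regression.

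On the side of lower bounds, \cite{FHL23} consider JL transforms of optimal dimension of the form $s^{-1/2}\bar S$, where $\bar S$ is computed by a linear circuit with coefficients bounded by one. They show that $\Omega(m\log s)$ operations are needed. Our transform has this form with $s\ge m$. Within this class, our bound $O(n+m^{1+\gamma})$ therefore cannot be improved beyond $O(n+m\log m)$.

For the full Walsh--Hadamard transform, Alman and Rao \cite{AlR23} used matrix non-rigidity to lower the leading constant. A recent preprint computes the full discrete Fourier transform in $O(n(\log n)^{1-10^{-13}})$ exact complex operations \cite{OAI26a}. A later preprint \cite{OAI26b}, which we have not been able to consult, returns to the exponent of the logarithm. Whatever that exponent is, Morgenstern's bound \cite{Mor73} forces circuits of size $o(n\log n)$ for the full transforms to use unbounded coefficients. We do not use these results. Our circuits compute part of the transform, have linear size, and use only the coefficients $\pm1$.

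\section{Our techniques and results}
Table~\ref{tab:results} lists our bounds. Time is measured on a RAM with words of $O(\log(n+m))$ bits, on which adding or subtracting two data values takes one step. All index computations are counted. We call an algorithm \emph{additive} if it only copies, adds and subtracts data values, in an order that does not depend on them. Such an algorithm multiplies by an integer matrix, and it is correct for data from any abelian group.

\begin{table}[t]
\centering
\caption{Running times, for constants $\alpha,\gamma>0$. The regression bounds are stated for constant failure probability and $m\le n^{1-\gamma}$.}
\label{tab:results}
\begin{tabular}{|l|l|l|}
\hline
\textbf{Problem} & \textbf{Time} & \textbf{Reference}\\ \hline\hline
\multicolumn{3}{|l|}{JL transform with $m=O(\log(1/\delta)/\eps^2)$}\\ \hline
\quad $m\le n^{1/2-\gamma}$ & $O(n\log m)$ & \cite{AL09}\\ \hline
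\quad $m\le n^{1-\gamma}$ & $O(n)$ & Theorem~\ref{thm:jl}\\ \hline
\quad any $m$ & $O(n+m^{1+\gamma})$ & Theorem~\ref{thm:jl}\\ \hline\hline
\multicolumn{3}{|l|}{$m$ prescribed Walsh--Hadamard coefficients}\\ \hline
\quad any $m\ge2$ & $O(n\log m)$ & \cite{AL09}\\ \hline
\quad $m\le n^{1-\gamma}$ & $O(n)$ & Theorem~\ref{thm:wht}\\ \hline\hline
Moments of order at most $(\frac12-\alpha)\log_2n$ & $O(n)$ & Theorem~\ref{thm:moments}\\ \hline\hline
$k$-sparse $\ell_2$ regression, $m=O(k\log(ed/k)/\eps^2)$ & $O(nd)$ & Corollary~\ref{cor:sparse}\\ \hline
LASSO, $m=O(\log(2d)/(\lambda\eps)^2)$ & $O(nd)$ & Corollary~\ref{cor:lasso}\\ \hline
\end{tabular}
\end{table}

This section states the results and explains the ideas. Complete proofs are in Appendices~\ref{app:exact}--\ref{app:regression}, and the results that we take from the literature are stated in Appendix~\ref{app:basics}.

\subsection{Dimension reduction in linear time}
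The following is our main theorem.

\begin{restatable}{theorem}{thmJL}\label{thm:jl}
There is an absolute constant $C$ such that for all $\gamma\in(0,1]$, $n\ge1$ and $\eps,\delta\in(0,1/2)$ there is an $(\eps,\delta)$-JL transform $S\in\R^{m\times n}$ with $m\le C\log(1/\delta)/\eps^2$ and the following property. We have $S=\rho\bar S$ for a fixed scalar $\rho$, and additive algorithms multiply any vector by $\bar S$ or by $\bar S^T$ in worst-case time $O_\gamma(n+m^{1+\gamma})$.

Within the same time, $S$ can be sampled up to total variation distance $\min\{1/100,\,n^{-\gamma/500}\}$.
\end{restatable}

For $m\le n^{1-\gamma}$ both the dimension and the time are optimal up to constant factors. Indeed, each column of a JL transform is non-zero with probability at least $1-\delta$, so $\Omega(n)$ input entries have to be read. The sampling error in the last sentence comes from a single event that does not depend on $x$. It is incurred once, however many vectors are embedded.

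The running time does not rely on unbounded precision. The entries of $\bar S$ are polynomially bounded integers. If the inputs are integers of $O(\log(n+m))$ bits, then so are the outputs, and we obtain them exactly by running the algorithm modulo a power of two with $O(\log(n+m))$ bits.

The transform first applies random signs and keeps $N\approx n^{1-\gamma/4}$ Walsh--Hadamard coefficients. This preserves norms by known results \cite{RV08,KW11}, and Theorem~\ref{thm:wht} below makes it take linear time. It remains to go from $N$ to the optimal $m$, and for this we can afford a small power of $n$ operations per coordinate. We spread out the vector with a second randomized Hadamard product, mix it with random signs along the edges of an expander, and keep $m$ Hadamard coefficients of the result. The output is then, up to a small error, a Rademacher series, which we analyze through its operator norm as in \cite{AL09}. The expander removes the logarithmic losses from this norm. Repeated Hadamard products were used for spreading in \cite{AL09,AR14}, and uncertainty principles were combined with expanding graphs in \cite{Ind07,GLR10}.

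\subsection{Exact transforms}
\paragraph{Prescribed Walsh--Hadamard coefficients}
Let $n=2^r$, and index the coordinates by subsets of $[r]$. The Walsh--Hadamard coefficients of $x$ are
\[
\hat x(\xi)=\sum_{z\subseteq[r]}(-1)^{|\xi\cap z|}x(z),\qquad \xi\subseteq[r].
\]

\begin{restatable}{theorem}{thmWHT}\label{thm:wht}
Let $\gamma\in(0,1)$ and $n=2^r$. There is a deterministic additive algorithm that preprocesses a vector $x$ of length $n$ in time $O_\gamma(n)$ and then returns any requested coefficient $\hat x(\xi)$ in time $O_\gamma(n^\gamma)$. In particular, any $n^{1-\gamma}$ coefficients can be computed in total time $O_\gamma(n)$.
\end{restatable}

Nothing is assumed about the other coefficients, so this differs from a sparse Fourier transform. We follow the proof by Alman and Williams \cite{AW17} that the Hadamard matrix is not rigid. Outside a few rows and columns, the matrix is the sum of a low-degree polynomial in $|\xi\cap z|$ and a matrix with sparse rows. The sparse part is cheap because we need few of its rows. The polynomial part has low rank, but low rank alone does not give a linear time algorithm. To apply it we must compute the \emph{moments}
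\[
\mu_x(J)=\sum_{z\supseteq J}x(z)
\]
for all sets $J$ of size at most $(\frac12-\alpha)r$, and also apply the transpose of this map. Yates's algorithm \cite{Yat37} computes all moments in time $O(r2^r)$. Trimming it to the sets that are needed, as in \cite{BHKK10}, saves only a constant factor here. Removing the factor $r$ is the central step of this paper.

\paragraph{Low-order moments}
\begin{restatable}{theorem}{thmMoments}\label{thm:moments}
Let $\alpha\in(0,1/4)$ and let $0\le\ell\le(\frac12-\alpha)r$ be an integer. Let $Z$ be the map $x\mapsto(\mu_x(J))_{|J|\le\ell}$. For all $r\ge r_0(\alpha)$, deterministic additive algorithms apply $Z$ and $Z^T$ in time $O(2^r/\alpha^2)$.
\end{restatable}

The map $Z^T$ evaluates a multilinear polynomial of degree at most $\ell$ at all points of $\{0,1\}^r$. Over $\mathbb F_2$, the theorem thus gives encoders of linear size for Reed--Muller codes of order at most $(\frac12-\alpha)r$.

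The idea is as follows. Take a block $B$ of $w$ elements of $[r]$, where $w$ is a large constant, and run Yates's algorithm on these elements only. This splits $x$ into $2^w$ arrays, one for each possible value of $J\cap B$. If $|J|\le\ell$ and $B$ is random, then $J\cap B$ very likely has noticeably fewer than $w/2$ elements. Only a small fraction of the arrays belong to such intersections. Discarding the others shrinks the problem by a large factor, at a constant cost per entry. The price is that we lose the moments for which $J\cap B$ is large.

To recover them, we first cut $x$ into $W=\poly(r)$ pieces and let the block $B$ vary with the piece. For \emph{every} $J$ of size at most $\ell$, only a small fraction of the pieces then lose their moment at $J$. Which pieces these are depends on $J$, but an erasure code handles all small erasure patterns at once. So we also form $W/4$ sparse parity checks of the pieces, and we recurse on them too. Since moments are linear, the moment of a parity check is the parity check of the moments. The lost values can therefore be decoded separately for each $J$.

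The recursive calls together have half the size of the input, so the work on the way down is a geometric series. Decoding is more expensive per value, but it happens on the way up, where only an exponentially small fraction of the $2^r$ sets $J$ is involved. The sparse checks and their peeling decoder come from linear time codes \cite{Spi96,LMSS01}. Coding across subproblems is also the idea behind Uhlig's mass production theorem \cite{Uhl74} and batch codes \cite{IKOS04}.

\subsection{Sparse regression and LASSO}
A net argument extends Theorem~\ref{thm:jl} to unions of subspaces.

\begin{restatable}{corollary}{corSparse}\label{cor:sparse}
Let $1\le k\le d$, $\eps,\delta\in(0,1/2)$ and $\gamma\in(0,1]$. There is an oblivious sketch $S\in\R^{m\times n}$ with $m=O((k\log(ed/k)+\log(1/\delta))/\eps^2)$ such that for all $A\in\R^{n\times d}$ and $b\in\R^n$, with probability at least $1-\delta$,
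\begin{equation}\label{eq:embed}
\big|\norm{Sy}_2^2-\norm{y}_2^2\big|\le\eps\norm{y}_2^2
\end{equation}
for all $y=Ax-tb$ with $x$ being $k$-sparse and $t\in\R$. The pair $SA,Sb$ can be computed in time $O_\gamma(d(n+m^{1+\gamma}))$.
\end{restatable}

A $k$-sparse minimizer of $\norm{SAx-Sb}_2$ is then a $(1+O(\eps))$-approximate solution. The number of rows matches the lower bound of \cite[Theorem~1]{MMMRSW23}, and for $m\le n^{1-\gamma}$ the time is that of reading a dense matrix $A$. Taking $A=I$ and $b=0$ gives RIP matrices of order $k$ with $O(k\log(en/k)/\eps^2)$ rows. These matrices and their transposes can be applied to a vector in time $O_\gamma(n+m^{1+\gamma})$.

The same sketch attains the dimension that \cite[Theorem~12]{MMMRSW23} obtained for LASSO with Gaussian matrices.

\begin{restatable}{corollary}{corLasso}\label{cor:lasso}
Let $\lambda\in(0,1)$, $\eps,\delta\in(0,1/2)$ and $\gamma\in(0,1]$. There is an oblivious sketch $S$ with $m=O((\lambda^{-2}\log(2d)+\log(1/\delta))/\eps^2)$ rows such that the following holds whenever $b$ and the columns of $A$ have Euclidean norm at most one. With probability at least $1-\delta$, every minimizer $\tilde x$ of $\norm{SAx-Sb}_2^2+\lambda\norm{x}_1$ satisfies
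\[
\norm{A\tilde x-b}_2^2+\lambda\norm{\tilde x}_1\le(1+\eps)\min_{x\in\R^d}\big(\norm{Ax-b}_2^2+\lambda\norm{x}_1\big).
\]
The pair $SA,Sb$ can be computed in time $O_\gamma(d(n+m^{1+\gamma}))$.
\end{restatable}

\section{Conclusion}
We have shown that Euclidean sketches of optimal dimension can be applied in linear time as soon as they compress by a power of $n$. This covers point sets, restricted isometries and sparse least squares, and the same running time is available for LASSO. All of it follows from an exact linear time algorithm for prescribed Walsh--Hadamard coefficients.

Several questions remain. For $m=n^{1-o(1)}$ our bound is not linear, and it would be interesting to reach $O(n+m\log m)$ throughout. Our results are asymptotic: the constants and the threshold $r_0(\alpha)$ are large, and we make no claim about practical speed or about stability in floating point arithmetic. Our running time also depends on $nd$ and not on the number of non-zero entries of $A$. Finally, we do not know whether the sketches of \cite{MMMRSW23} for $\ell_p$ and hinge-like losses have linear time counterparts of the same dimension.

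\clearpage
\appendix

\section{Exact transforms in linear time}\label{app:exact}
\subsection{Low-order moments}

\thmMoments*

\noindent The proof has three steps.
\begin{enumerate}
\item From one array we build a collection of smaller arrays, its children, of half the total size.
\item We show that the low-order moments of the children determine those of the parent.
\item We recurse to depth about $\log_2r$, where Yates's algorithm becomes affordable.
\end{enumerate}

An \emph{array on} $R\subseteq[r]$ is a family $x=(x(z))_{z\subseteq R}$, stored in lexicographic order. Its size is $2^{|R|}$, and its moments are $\mu_x(J)=\sum_{J\subseteq z\subseteq R}x(z)$ for $J\subseteq R$. The order of $\mu_x(J)$ is $|J|$. A \emph{pass} on $i\in R$ adds $x(z\cup\{i\})$ to $x(z)$ for every $z\not\ni i$, which takes time $O(2^{|R|})$. After one pass on each element of a set $B\subseteq R$, the entry at $I\cup z$, for $I\subseteq B$ and $z\subseteq R\setminus B$, equals
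\begin{equation}\label{eq:passes}
\sum_{I\subseteq v\subseteq B}x(v\cup z).
\end{equation}
The case $B=R$ is Yates's algorithm, which gives all moments in time $O(|R|2^{|R|})$.

Let $\Delta$ and $\beta\le1$ be the absolute constants of Lemma~\ref{lem:checks}, and set
\[
w=\Big\lceil\frac{8\ln(4/\beta)}{\alpha^2}\Big\rceil,\qquad
\tau=\Big(\frac12-\frac\alpha4\Big)w,\qquad
s=\lceil w\log_2r\rceil,\qquad W=2^s,\qquad h=\lceil\log_2r\rceil .
\]
These parameters and $\ell$ stay fixed during the recursion. Note that $e^{-\alpha^2w/8}\le\beta/4$ and $h(s+w)=O(w\log^2r)$. We take $r_0(\alpha)$ large enough that $h(s+w)\le\alpha r$ and that Lemma~\ref{lem:checks} applies to $W$. Fix the graph given by that lemma. We call its right vertices \emph{checks}, and write $u\sim c$ if the left vertex $u$ is adjacent to the check $c$.

\paragraph{The children of an array}
Let $x$ be an array on $R$, where $|R|\ge(1-\alpha)r+s$. Let $R_0$ consist of the first $s$ elements of $R$ and put $R_1=R\setminus R_0$. For $u\subseteq R_0$, the \emph{piece} $x_u$ is the array on $R_1$ given by $x_u(z)=x(u\cup z)$. We identify the $W$ subsets $u$ with the left vertices of the graph.

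Assign to each $u$ a $w$-element set $B_u\subseteq R_1$ by going cyclically through all such sets. Since $W\ge r^w\ge\binom{|R_1|}{w}$, each set is used at most $2W/\binom{|R_1|}{w}$ times. The children of $x$ are the following arrays:
\begin{align*}
x_{u,I}(z)&=\sum_{I\subseteq v\subseteq B_u}x_u(v\cup z)
&&\text{on $R_1\setminus B_u$, for each $u$ and each $I\subseteq B_u$ with $|I|\le\tau$},\\
y_c(z)&=\sum_{u\sim c}x_u(z)
&&\text{on $R_1$, for each check $c$}.
\end{align*}

\begin{lemma}\label{lem:down}
There are at most $2^{s+w}$ children, and their total size is at most $2^{|R|}/2$. An additive algorithm computes them in time $O(w2^{|R|})+\poly(W)$.
\end{lemma}
\begin{proof}
By Hoeffding's inequality, a $w$-element set has at most $2^we^{-2(\alpha/4)^2w}\le2^w/4$ subsets of size at most $\tau$. So there are at most $W2^w/4$ arrays $x_{u,I}$, each of size $2^{|R|-s-w}$. There are at most $W/4$ arrays $y_c$, each of size $2^{|R|-s}$. Each of the two kinds thus has total size at most $2^{|R|}/4$.

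The pieces are contiguous segments of $x$. Each piece is added to at most $\Delta$ of the arrays $y_c$, which takes time $O(\Delta2^{|R|})$ in all. Next we make one pass over $x_u$ on each element of $B_u$. By \eqref{eq:passes}, the result contains all the arrays $x_{u,I}$. To extract them we scan the result in order, read off $I$ from $w$ bits of the index, and append the entry to $x_{u,I}$ if $|I|\le\tau$. This takes time $O(w)$ per entry and leaves every child in lexicographic order. Listing the sets $B_u$ and setting up the children takes time $\poly(W)$.
\end{proof}

\begin{lemma}\label{lem:up}
Let $M=\sum_{j\le\ell}\binom rj$. Given the moments of order at most $\ell$ of all children, an additive algorithm computes the moments of order at most $\ell$ of $x$ in time $M\poly(W)$.
\end{lemma}
\begin{proof}
Fix $J\subseteq R_1$ with $|J|\le\ell$. We first determine $\mu_{x_u}(J)$ for all $u$. Let $E=\{u:|J\cap B_u|>\tau\}$. For $u\notin E$ the array $x_{u,J\cap B_u}$ is a child, and by its definition
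\[
\mu_{x_u}(J)=\mu_{x_{u,J\cap B_u}}(J\setminus B_u).
\]
The right-hand side has order at most $\ell$, so it is known.

We claim that $|E|\le\beta W$. Since $|R_1|\ge(1-\alpha)r$,
\[
\frac{|J|}{|R_1|}\le\frac{1/2-\alpha}{1-\alpha}\le\frac12-\frac\alpha2 .
\]
By Hoeffding's inequality for sampling without replacement, the fraction of $w$-element sets $B\subseteq R_1$ with $|J\cap B|>\tau$ is at most $e^{-2(\alpha/4)^2w}\le\beta/4$. No set is used more than $2W/\binom{|R_1|}{w}$ times, so $|E|\le\beta W/2$.

By linearity, every check $c$ satisfies
\begin{equation}\label{eq:check}
\mu_{y_c}(J)=\sum_{u\sim c}\mu_{x_u}(J),
\end{equation}
and the left-hand side is known. As long as $E$ is non-empty, Lemma~\ref{lem:checks} provides a check with exactly one neighbor $u\in E$. For this check, \eqref{eq:check} has a single unknown term, which we find by subtraction. We remove $u$ from $E$ and repeat until all values $\mu_{x_u}(J)$ are known.

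Finally, for $J_0\subseteq R_0$ we have
\[
\mu_x(J_0\cup J)=\sum_{J_0\subseteq u\subseteq R_0}\mu_{x_u}(J).
\]
Every subset of $R$ of size at most $\ell$ has the form $J_0\cup J$ with $|J|\le\ell$. There are at most $M$ sets $J$. We keep the moments of each array in a binary trie, so that an access takes time $O(r)$. As $r\le W$, all the work for one $J$ takes time $\poly(W)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Starting from the input array on $[r]$, we form children recursively down to depth $h$. Each step removes at most $s+w$ elements from the ground set. An array at depth $j<h$ thus has a ground set of size at least $r-(h-1)(s+w)\ge(1-\alpha)r+s$, so its children are defined. At depth $h$ we run Yates's algorithm. We then return to the root using Lemma~\ref{lem:up}.

By Lemma~\ref{lem:down}, the arrays at depth $j$ have total size at most $2^{r-j}$. Apart from the $\poly(W)$ terms, the descent therefore takes time
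\[
\sum_{j<h}O(w2^{r-j})=O(2^r/\alpha^2).
\]
Yates's algorithm takes time $O(r2^{r-h})=O(2^r)$ on all arrays at depth $h$ together.

The remaining work is at most $M\poly(W)$ per node of the recursion tree. This includes constructing the graph and copying the low-order moments at the leaves into tries. The tree has at most $2\cdot2^{h(s+w)}$ nodes, and $M\le2^re^{-2\alpha^2r}$ by Hoeffding's inequality. The total is
\[
2^r\cdot e^{-2\alpha^2r}\cdot2^{O(w\log^2r)},
\]
which is at most $2^r$ if $r_0(\alpha)$ is large enough.

The sets $E$ and the order of decoding do not depend on the data, so the algorithm is additive. The statement for $Z^T$ follows from Lemma~\ref{lem:transpose}.
\end{proof}

\subsection{Prescribed Walsh--Hadamard coefficients}
The decomposition in the next proof is a variant of the one in \cite{AW17}.

\thmWHT*
\begin{proof}
Let $h_2$ be the binary entropy function, and choose $\alpha\in(0,1/8)$ with $h_2(4\alpha)\le\gamma/2$. We may assume that $r$ is large in terms of $\gamma$. Put $\ell=\lfloor(\frac12-\alpha)r\rfloor$, let $Z$ be as in Theorem~\ref{thm:moments}, and define
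\[
K=Z^T\diag\big((-2)^{|J|}\big)Z,\qquad\text{that is,}\qquad
K(\xi,z)=\sum_{J\subseteq\xi\cap z,\ |J|\le\ell}(-2)^{|J|}.
\]
By the binomial theorem,
\begin{equation}\label{eq:agree}
K(\xi,z)=(-1)^{|\xi\cap z|}\qquad\text{whenever }|\xi\cap z|\le\ell .
\end{equation}
The diagonal factor acts on at most $ne^{-2\alpha^2r}$ values, and each needs at most $r$ doublings and a change of sign. With Theorem~\ref{thm:moments}, we can therefore apply $K$ additively in time $O(n/\alpha^2)$.

Call a set \emph{large} if its complement in $[r]$ has at most $\ell$ elements. Write $x=x_1+x_2$, where $x_1$ is supported on the large sets and $x_2$ on the others. Define
\[
x'(z)=(-1)^{|z|}x(z),\qquad x''(z)=x_1(z^c).
\]
A table of all cardinalities $|z|$ can be filled in time $O(n)$, so these vectors take time $O(n)$ to form. The preprocessing stores $x$, $Kx'$, $Kx''$ and $Kx_2$. Now let $\xi$ be a query.

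\paragraph{Large query}
We have $(-1)^{|\xi\cap z|}=(-1)^{|z|}(-1)^{|\xi^c\cap z|}$ and $|\xi^c\cap z|\le\ell$ for all $z$. By \eqref{eq:agree}, $\hat x(\xi)=(Kx')(\xi^c)$.

\paragraph{Other queries}
Suppose that $\xi$ is not large. The same identity with the roles of $\xi$ and $z$ exchanged gives $\hat x_1(\xi)=(-1)^{|\xi|}(Kx'')(\xi)$. Hence
\[
\hat x(\xi)=(-1)^{|\xi|}(Kx'')(\xi)+(Kx_2)(\xi)+\sum_{z\text{ not large}}\Big((-1)^{|\xi\cap z|}-K(\xi,z)\Big)x(z).
\]
By \eqref{eq:agree}, a coefficient in the last sum vanishes unless $|\xi\cap z|\ge\ell+1$. Both $\xi$ and $z$ have at most $r-\ell-1$ elements, so in that case
\[
|\xi\triangle z|=|\xi|+|z|-2|\xi\cap z|\le2r-4(\ell+1)<4\alpha r .
\]
It is thus enough to enumerate the Hamming ball of radius $4\alpha r$ around $\xi$, which has at most $2^{h_2(4\alpha)r}\le n^{\gamma/2}$ elements. Each coefficient is an integer of absolute value at most $3^r+1$, and it can be computed from $|\xi\cap z|$ in time $\poly(r)$. We multiply by it with $O(r)$ doublings and additions. The query time is $n^{\gamma/2}\poly(r)=O_\gamma(n^\gamma)$.
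\end{proof}

\section{The Johnson--Lindenstrauss transform}\label{app:jl}

\thmJL*

We write $H_\nu$ for the $\nu\times\nu$ Walsh--Hadamard matrix with entries $\pm\nu^{-1/2}$, which is symmetric and orthogonal. For a matrix $X$, we denote the operator norm by $\norm{X}$, the Frobenius norm by $\norm{X}_F$, and submatrices by $X_{I,J}$. For a square matrix we put $\norm{X}_{(s)}=\max_{|I|\le s}\norm{X_{I,I}}$. A \emph{random sign matrix} is a diagonal matrix with independent uniform $\pm1$ entries on the diagonal.

\subsection{Construction}
Let $c_0$ be the constant of Lemma~\ref{lem:hw}, and put $C_0=9(2+\sqrt{3/c_0})^2$ and $L=\lceil\ln(12/\delta)\rceil$. Let $m$ be the smallest power of two with $m\ge C_0L/\eps^2$.

By padding the input with zeros, we may assume that $n$ is a power of two with $n\ge m^{1+\gamma}$ and $n\ge n_0(\gamma)$. The threshold $n_0(\gamma)$ depends only on $\gamma$, and is taken large enough for the estimates below. We have to achieve time $O_\gamma(n)$ for this padded $n$.

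Let $N$ be the largest power of four with $N\le n^{1-\gamma/4}$, and put $\kappa=n^{\gamma/200}$. Since $m\le n^{1-\gamma/2}$, we have $N/m\ge n^{\gamma/4}/4$. Lemma~\ref{lem:expander} gives $N\times N$ permutation matrices $\Pi_1,\dots,\Pi_T$, with $T\le8\kappa^{34}\le\kappa^{35}$, whose average $P$ satisfies
\begin{equation}\label{eq:mix}
\norm{P-\mathbf 1\mathbf 1^T/N}\le\kappa^{-2}.
\end{equation}
As $\kappa^{38}=n^{0.19\gamma}$, we have
\begin{equation}\label{eq:slack}
T\kappa^3m\le N\qquad\text{and}\qquad TN\log_2 n\le n .
\end{equation}

If $t$ divides $\nu$, a \emph{stratified sample} of $t$ rows of $H_\nu$ is obtained by splitting the rows into $t$ consecutive groups of equal size, and choosing one row from each group uniformly and independently. Our construction has a \emph{seed} that consists of three independent matrices:
\begin{itemize}
\item $\Phi\in\R^{N\times n}$ is $\sqrt{n/N}$ times a stratified sample of $N$ rows of $H_n$;
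\item $U=H_ND_0H_N$ for a random sign matrix $D_0$;
\item $G\in\R^{m\times N}$ is a stratified sample of $m$ rows of $H_N$.
\end{itemize}
The matrix $U$ is orthogonal. The rows of $G$ are orthonormal, and each of its columns has squared norm $m/N$. With further independent random sign matrices $D_1,D_2,D'_1,\dots,D'_T$, we set
\[
S=\Gamma\,UD_2\,\Phi D_1,\qquad\text{where}\qquad
\Gamma=\sqrt{\frac{N}{mT}}\;G\sum_{t=1}^TD'_t\Pi_t .
\]

\begin{definition}
The seed is \emph{good} if
\begin{enumerate}
\item[(a)] $\norm{\Phi^T\Phi-I}_{(40L)}\le\eps/12$;
\item[(b)] $\norm{U_{I,J}}^2\le\kappa L/N$ for all sets $I,J$ of size at most $L$;
\item[(c)] $\norm{G_{[m],J}}^2\le\kappa m/N$ for all sets $J$ of size at most $m$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:seed}
The seed is good with probability at least $1-n^{-\gamma/500}$.
\end{lemma}
\begin{proof}
Let $a_1,\dots,a_t\in\{\pm1\}^\nu$ be $\sqrt\nu$ times the rows of a stratified sample, and let $X=\frac1t\sum_ia_ia_i^T$. The summands are independent and $\E X=I$. For $s\le t$, put $\theta=\E\norm{X-I}_{(s)}$. Symmetrization with random signs $\sigma_i$, Lemma~\ref{lem:rv} and Jensen's inequality give
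\[
\theta\le\frac2t\,\E\Big\|\sum_i\sigma_ia_ia_i^T\Big\|_{(s)}\le\eta\sqrt{1+\theta},
\qquad\text{where }\eta=2C_1\sqrt{s/t}\,\ln^2(2\nu).
\]
It follows that $\theta\le\eta+\eta^2$.

For (a), take $(\nu,t,s)=(n,N,40L)$, so that $X=\Phi^T\Phi$. Since $L\le\eps^2m$, we have $\eta=O(\eps\sqrt{m/N}\log^2n)=O(\eps n^{-\gamma/8}\log^2n)$. By Markov's inequality, (a) fails with probability $O(n^{-\gamma/8}\log^2n)$.

For (c), take $(\nu,t,s)=(N,m,m)$, so that $X=(N/m)G^TG$. Then $\E\norm{X}_{(m)}\le1+\theta=O(\log^4n)$. Condition (c) says that $\norm{X}_{(m)}\le\kappa$, so it fails with probability $O(\kappa^{-1}\log^4n)$.

For (b), let $a_1,\dots,a_N$ be all rows of $\sqrt NH_N$. Then $U=\frac1N\sum_i\sigma_ia_ia_i^T$ and $\sum_ia_ia_i^T=NI$. Lemma~\ref{lem:rv} gives $\E\norm{U}_{(2L)}=O(\sqrt{L/N}\log^2n)$. Every matrix $U_{I,J}$ in (b) has norm at most $\norm{U}_{(2L)}$, so (b) fails with probability $O(\kappa^{-1/2}\log^2n)$.

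The three probabilities sum to $O(n^{-\gamma/400}\log^4n)$, which is at most $n^{-\gamma/500}$ for $n\ge n_0(\gamma)$.
\end{proof}

\subsection{Norm preservation and running time}
We now fix a good seed. Call a unit vector $z\in\R^N$ \emph{spread} if $\norm{z_I}_2^2\le\kappa^2L/N$ for all sets $I$ of size $L$. The first lemma uses the decomposition into blocks of decreasing magnitude from \cite{KW11}.

\begin{lemma}\label{lem:spread}
For every unit vector $y\in\R^N$, the vector $UD_2y$ is spread with probability at least $1-2e^{-L}$.
\end{lemma}
\begin{proof}
Sort the coordinates by decreasing $|y_i|$ and cut them into blocks $J_0,J_1,\dots$ of size $L$, where the last block may be shorter. For $j\ge1$ we have $\norm{y_{J_j}}_\infty^2\le\norm{y_{J_{j-1}}}_2^2/L$.

Fix $I$ with $|I|=L$. By (b), the block $J_0$ contributes a vector of norm at most $\sqrt{\kappa L/N}$ to $(UD_2y)_I$. The other blocks contribute $F\sigma$, where $F=U_{I,J_0^c}\diag(y_{J_0^c})$ and $\sigma$ is a vector of independent signs. Again by (b),
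\[
\norm{F}_F^2=\sum_{i\notin J_0}y_i^2\norm{U_{I,\{i\}}}^2\le\frac{\kappa L}{N},
\qquad
\norm{F}^2=\norm{FF^T}\le\sum_{j\ge1}\norm{U_{I,J_j}}^2\norm{y_{J_j}}_\infty^2\le\frac\kappa N .
\]
Apply Lemma~\ref{lem:hw} with $t^2=\kappa L(1+\ln N)/(c_0N)$. Except with probability $2e^{-L}N^{-L}$, we get
\[
\norm{(UD_2y)_I}_2\le\Big(2+\sqrt{(1+\ln N)/c_0}\Big)\sqrt{\kappa L/N}\le\kappa\sqrt{L/N},
\]
where the last step uses $n\ge n_0(\gamma)$. A union bound over the at most $N^L$ sets $I$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:last}
For every spread unit vector $z$, we have $\big|\norm{\Gamma z}_2-1\big|\le\eps/3$ with probability at least $1-2e^{-L}$.
\end{lemma}
\begin{proof}
Write $z=z'+z''$, where $z'$ keeps the $L$ entries of largest magnitude. Since $z$ is spread, and by \eqref{eq:slack},
\begin{equation}\label{eq:split}
\norm{z'}_2\le\kappa\sqrt{L/N}\le\sqrt{L/m},\qquad\norm{z''}_\infty^2\le\kappa^2/N .
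\end{equation}
Each vector $D'_t\Pi_tz'$ has at most $L\le m$ non-zero entries. By (c) and \eqref{eq:slack}, for every choice of signs,
\begin{equation}\label{eq:head}
\norm{\Gamma z'}_2\le\sqrt{\frac N{mT}}\cdot T\sqrt{\frac{\kappa m}N}\cdot\kappa\sqrt{\frac LN}
=\sqrt{\frac{T\kappa^3L}{N}}\le\sqrt{\frac Lm}.
\end{equation}

Next, $\Gamma z''=F\sigma$, where $\sigma$ lists the $TN$ signs of $D'_1,\dots,D'_T$, and the column $(t,i)$ of $F$ is $\sqrt{N/(mT)}\,(\Pi_tz'')_i\,Ge_i$. As $\norm{Ge_i}_2^2=m/N$, we have $\norm{F}_F=\norm{z''}_2$.

To bound $\norm F$, let $u\in\R^m$ be a unit vector. Then $v=G^Tu$ is also a unit vector. Define $p_i=v_i^2$ and $q_i=(z''_i)^2$, so that
\[
\norm{F^Tu}_2^2=\frac N{mT}\sum_{t,i}p_i(\Pi_tq)_i=\frac Nm\,p^TPq .
\]
Write $p=p'+p''$, where $p'$ keeps the $m$ largest entries. By (c), $\norm{p'}_1\le\kappa m/N$, and hence $\norm{p''}_\infty\le\kappa/N$. We also have $\norm{p''}_1\le1$, $\norm q_1\le1$ and $\norm q_\infty\le\kappa^2/N$. By \eqref{eq:slack},
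\[
(p')^TPq\le\norm{p'}_1\norm q_\infty\le\frac{\kappa^3m}{N^2}\le\frac1N .
\]
By \eqref{eq:mix} and the inequality $\norm\cdot_2^2\le\norm\cdot_1\norm\cdot_\infty$,
\[
(p'')^TPq\le\frac1N+\kappa^{-2}\norm{p''}_2\norm q_2\le\frac1N+\kappa^{-2}\,\frac{\kappa^{3/2}}N\le\frac2N .
\]
Thus $\norm F^2\le3/m$. By Lemma~\ref{lem:hw}, except with probability $2e^{-L}$,
\[
\big|\norm{\Gamma z''}_2-\norm{z''}_2\big|\le\sqrt{3L/(c_0m)} .
\]
Together with \eqref{eq:split} and \eqref{eq:head}, this gives $\big|\norm{\Gamma z}_2-1\big|\le(2+\sqrt{3/c_0})\sqrt{L/m}\le\eps/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jl}]
The distribution of the theorem is that of $S$ conditioned on the seed being good. By our choice of $m$, we have $m\le C\log(1/\delta)/\eps^2$ for an absolute constant $C$.

Let $x$ be a unit vector. By (a) and Lemma~\ref{lem:kw}, we have $\norm{\Phi D_1x}_2\in[1-\eps/3,1+\eps/3]$ except with probability $\delta/3$. Fix such a $D_1$ and let $y=\Phi D_1x/\norm{\Phi D_1x}_2$. By Lemmas~\ref{lem:spread} and~\ref{lem:last}, the norm $\norm{\Gamma UD_2y}_2$ lies in the same interval except with probability $4e^{-L}\le\delta/3$. The product of the two norms is $\norm{Sx}_2$, and it lies in $[1-\eps,1+\eps]$. So $S$ is an $(\eps,\delta)$-JL transform.

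Pulling out all normalizations gives $S=\rho\bar S$ with $\rho=(N^3mT)^{-1/2}$, where $\bar S$ has integer entries of absolute value at most $N^3T$. To compute $\bar Sx$, we first flip signs and compute $N\le n^{1-\gamma/4}$ Walsh--Hadamard coefficients. This takes time $O_\gamma(n)$ by Theorem~\ref{thm:wht}. The rest consists of sign flips, three ordinary fast Walsh--Hadamard transforms of length $N$, and the sum of $T$ signed permutations of a vector of length $N$. This takes time $O(TN\log n)$, which is $O(n)$ by \eqref{eq:slack}. All steps are additive, and Lemma~\ref{lem:transpose} gives the same bound for $\bar S^T$.

Drawing $S$ without the conditioning requires $O(n)$ random signs and $N+m$ random indices, which is $O(n)$ random bits in total. By Lemma~\ref{lem:seed}, omitting the conditioning changes the distribution by at most $n^{-\gamma/500}$ in total variation. This is at most $1/100$ for $n\ge n_0(\gamma)$, and padding has only increased $n$.
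\end{proof}

\section{Sketching for sparse regression and LASSO}\label{app:regression}

\corSparse*
\begin{proof}
The vectors $y$ lie in a union of at most $\binom dk$ subspaces of dimension at most $k+1$. The unit sphere of each subspace has a $1/4$-net with at most $9^{k+1}$ points. The maximum absolute value of a quadratic form on the sphere is at most twice its maximum absolute value on such a net \cite[Section~4.4]{Ver18}.

Apply Theorem~\ref{thm:jl} with accuracy $\eps/6$ and failure probability $\delta/(9^{k+1}\binom dk)$. With probability at least $1-\delta$, all net points satisfy $|y^T(S^TS-I)y|\le\eps/2$, and this implies \eqref{eq:embed}. The bound on $m$ follows from $\binom dk\le(ed/k)^k$. We obtain $SA$ and $Sb$ by applying $S$ to $d+1$ vectors.
\end{proof}

For LASSO we pass from sparse vectors to vectors of small $\ell_1$ norm by Maurey's sampling argument, in the manner of Oliveira's transfer principle \cite{Oli16}.

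\corLasso*
\begin{proof}
Let $k=\lceil\lambda^{-2}\rceil\ge2$ and $\eta=\eps/18$. Take the sketch of Corollary~\ref{cor:sparse} with sparsity $\min\{k,d\}$ and accuracy $\eta$, and suppose that its guarantee holds. With $Q=S^TS-I$, we then have $|y^TQy|\le\eta\norm y_2^2$ on the span of $b$ and any $k$ or fewer columns $a_j$ of $A$. In particular, $|a_i^TQa_j|\le\eta$ for all $i,j$.

Fix $x\ne0$ and put $g=Ax-b$. Let $a$ be the random vector that equals $\norm x_1\operatorname{sign}(x_j)a_j$ with probability $|x_j|/\norm x_1$, so that $\E a=Ax$. Let $y$ be the average of $k$ independent copies of $a$, minus $b$. Then
\[
\E\,y^TQy=g^TQg+\frac1k\Big(\E\,a^TQa-(Ax)^TQ(Ax)\Big),\qquad
\E\norm y_2^2\le\norm g_2^2+\frac{\norm x_1^2}k .
\]
Each of the two terms in the large parentheses has absolute value at most $\eta\norm x_1^2$. Moreover, every outcome of $y$ satisfies $|y^TQy|\le\eta\norm y_2^2$. Since $1/k\le\lambda^2$, we obtain
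\begin{equation}\label{eq:maurey}
|g^TQg|\le\eta\norm g_2^2+3\eta(\lambda\norm x_1)^2 ,
\end{equation}
and this also holds for $x=0$.

Let $f$ and $f_S$ be the original and the sketched objective, with minimizers $x^*$ and $\tilde x$. Comparing with $x=0$ shows that both minimizers satisfy $\lambda\norm x_1\le2$. At both of them, \eqref{eq:maurey} therefore gives $|f_S(x)-f(x)|\le6\eta f(x)$. Hence
\[
f(\tilde x)\le\frac{f_S(\tilde x)}{1-6\eta}\le\frac{f_S(x^*)}{1-6\eta}\le\frac{1+6\eta}{1-6\eta}f(x^*)\le(1+\eps)f(x^*).\qedhere
\]
\end{proof}

\section{Basics on circuits, expanders and concentration}\label{app:basics}
This appendix collects the known results used above. The first is the transposition principle; see \cite[Chapter~13]{BCS97}.

\begin{lemma}[Transposition]\label{lem:transpose}
If an additive algorithm applies a $p\times q$ integer matrix $X$ in time $t$, then an additive algorithm applies $X^T$ in time $O(t+p+q)$.
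\end{lemma}
\begin{proof}
Run the algorithm once and record its steps as a directed acyclic graph with $O(t+p+q)$ edges of weight $\pm1$. The entry $X_{ij}$ is the sum, over all paths from input $j$ to output $i$, of the product of the weights. Reversing the edges gives a graph for $X^T$, which we evaluate by going through the record backwards.
\end{proof}

\begin{lemma}[Unique neighbors, \cite{CRVW02}]\label{lem:checks}
There are absolute constants $\Delta$ and $\beta\in(0,1]$ such that for every sufficiently large power of two $W$, one can construct in time $\poly(W)$ a bipartite graph with the following properties. It has $W$ left vertices, each of degree at most $\Delta$, and at most $W/4$ right vertices. For every non-empty set $E$ of at most $\beta W$ left vertices, some right vertex has exactly one neighbor in $E$.
\end{lemma}

The lossless expanders of \cite{CRVW02} have constant left degree $\Delta$ for any constant ratio between the two sides, and every such set $E$ has at least $\frac34\Delta|E|$ neighbors. Only $\Delta|E|$ edges leave $E$, so one of these neighbors receives exactly one of them.

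\begin{lemma}[Spectral expanders]\label{lem:expander}
Let $N$ be a power of four and $\kappa\ge2$. There are $T\le8\kappa^{34}$ permutation matrices of order $N$ whose average $P$ satisfies $\norm{P-\mathbf 1\mathbf 1^T/N}\le\kappa^{-2}$. Each of the permutations can be evaluated at a point in time $O(\log\kappa)$.
\end{lemma}
\begin{proof}
The normalized adjacency matrix of the Margulis--Gabber--Galil graph is the average of eight explicit affine permutations of $\Z_{\sqrt N}^2$. It is within $5\sqrt2/8$ of $\mathbf 1\mathbf 1^T/N$ in operator norm; see \cite{GG81} and \cite[Section~8]{HLW06}. Take its $j$-th power for $j=\lceil2\ln\kappa/\ln(8/(5\sqrt2))\rceil$. This is an average of $8^j\le8\kappa^{34}$ permutations, each a composition of $j$ affine maps.
\end{proof}

In the last three lemmas, $\sigma$ is a vector of independent uniform signs.

\begin{lemma}[{\cite{RV08}; see \cite[Lemma~12.36]{FR13}}]\label{lem:rv}
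There is an absolute constant $C_1$ such that for all $1\le s\le t\le\nu$ and all fixed $a_1,\dots,a_t\in\{\pm1\}^\nu$,
\[
\E\Big\|\sum_{i=1}^t\sigma_ia_ia_i^T\Big\|_{(s)}\le C_1\sqrt s\,\ln^2(2\nu)\,\Big\|\sum_{i=1}^ta_ia_i^T\Big\|_{(s)}^{1/2}.
\]
\end{lemma}

\begin{lemma}[{\cite[Theorem~3.1]{KW11}}]\label{lem:kw}
Let $\eps',\delta'\in(0,1)$, and suppose that $\norm{\Phi^T\Phi-I}_{(s)}\le\eps'/4$ for some $s\ge40\ln(4/\delta')$. Then for every unit vector $x$, with probability at least $1-\delta'$,
\[
\big|\norm{\Phi\diag(\sigma)x}_2^2-1\big|\le\eps' .
\]
\end{lemma}

\begin{lemma}[{\cite[Theorem~2.1]{RV13}}]\label{lem:hw}
There is an absolute constant $c_0>0$ such that for every non-zero real matrix $F$ and every $t\ge0$,
\[
\pr\Big[\big|\norm{F\sigma}_2-\norm F_F\big|>t\Big]\le2\exp\big(-c_0t^2/\norm F^2\big).
\]
\end{lemma}

\end{document}
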